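# The reachable space of the fractional heat equation on an interval

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the states which can be reached by the heat equation driven by the integral fractional Laplacian $(-\Delta)^s$ on an interval, for $1/2<s<1$. With square integrable controls in the singular boundary traces, they form exactly the Bergman space of a rhombus of half-angle $\pi/(4s)$. With controls in an exterior open set at positive distance from the interval, they form an explicit weighted Bergman–Sobolev space on the same rhombus. Neither space depends on the time, and the second does not depend on the control set. The second space is also an algebra, which gives local exact controllability of semilinear equations.

**MSC2020:** 93B03, 35R11, 30H20. **Keywords:** fractional Laplacian, reachable space, Bergman spaces, exterior control, Wiener–Hopf factorization.

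## 1. Introduction

This paper describes the reachable states of a nonlocal parabolic equation by means of holomorphic functions. Let $I=(0,1)$ and $s\in(1/2,1)$. Our first system is

$$
\begin{cases}
\partial_tu+(-\Delta)^su=0 & \text{in }(0,T)\times I,\\
u=0 & \text{in }(0,T)\times(\mathbb R\setminus\overline I),\\
\Gamma(s)\lim\limits_{x\to j,\ x\in I}|x-j|^{1-s}u(t,x)=g_j(t) & (j=0,1),\\
u(0,\cdot)=0,
\end{cases}\tag{1.1}
$$

with controls $g_0,g_1\in L^2(0,T)$. These singular traces are the nonlocal counterpart of Dirichlet data [1, 5, 7]. In our second system the control acts at a distance:

$$
\begin{cases}
\partial_tu+(-\Delta)^su=0 & \text{in }(0,T)\times I,\\
u=g\mathbf 1_W & \text{in }(0,T)\times(\mathbb R\setminus I),\\
u(0,\cdot)=0.
\end{cases}\tag{1.2}
$$

Here $W$ is a nonempty open set with $\overline W\cap\overline I=\emptyset$, and $g\in L^2((0,T)\times W)$.

For the classical heat equation, the reachable space was identified in several stages, by Martin, Rosier and Rouchon [20], Dardé and Ervedoza [9], Hartmann, Kellay and Tucsnak [14], Orsoni [24], and Kellay, Normand and Tucsnak [17]. Hartmann and Orsoni [16] finally proved that it is the Bergman space of the square with diagonal $I$. Further work treats lower-order perturbations, including nonlocal ones [11], higher dimensions [12, 26], and the cost of reaching a given state [13]. In these papers the principal part is a differential operator.

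Much less is known for the fractional equation. Null controllability for $s>1/2$ was proved for interior controls by Biccari and Hernández-Santamaría [4], for (1.2) by Warma and Zamorano [28], and for (1.1), in any dimension, by Biccari, Warma and Zuazua [5]. Interior and exterior null controllability fail for $s\le1/2$ [4, 28]. Hartmann and Koenig [15] study the null-controllable data of a half-heat equation by complex analysis. These results leave the following question open: *which functions are final states of (1.1) or (1.2)?* To our knowledge, even their domain of holomorphy had not been determined.

Let $D$ be the open rhombus with diagonal $I$ and half-angle $\pi/(4s)$ at $0$ and $1$. Informally, our answer is as follows.

*The final states of (1.1) are exactly the square integrable holomorphic functions on $D$. The final states of (1.2) are exactly the products $z^s(1-z)^sv(z)$, where $v$ is holomorphic on $D$ and $v''$ is square integrable for an explicit weight.*

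As $s\to1$, the rhombus becomes the square of [16]. As $s\to1/2$, where null controllability is lost, it opens into a vertical strip.

The classical proofs use Gaussian kernels, reflection at the endpoints, or the restriction of solutions to subintervals. None of these is available here. We use instead the half-line formulas of Kuznetsov and Kwaśnicki [18], a continuous superposition of images, and a compactness–uniqueness argument. The reduction to two sectors follows [14, 16, 24]. We also need the Green operator to act on spaces of holomorphic functions. Micu, Rovenţa and Tucsnak [21] obtained such bounds for the Dirichlet Laplacian, on rhombi of half-angle less than $\pi/4$, by moving the Green integral onto complex segments. Appendix I gives a nonlocal version of that device.

## 2. Notation and roadmap to the main results

### 2.1. Notation and statements

We set $\alpha=2s$, $\beta=2-2s$, $\Theta=\pi/(2\alpha)$, and
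$$
\Sigma=\{z\ne0:|\arg z|<\Theta\},\qquad D=\Sigma\cap(1-\Sigma),\qquad (Jf)(z)=f(1-z).
$$
The distances to the boundary in $\Sigma$ and in $D$ are
$$
\delta_\Sigma(z)=|z|\sin(\Theta-|\arg z|),\qquad 
\delta(x+iy)=\min(x,1-x)\sin\Theta-|y|\cos\Theta. \tag{2.1}
$$
The Bergman spaces $A^2_\gamma(\Sigma)$ and $A^2_\gamma(D)$ consist of the holomorphic functions which are square integrable for $\delta_\Sigma^\gamma\,dA$ and $\delta^\gamma dA$ respectively, where $dA$ is area measure. We omit $\gamma$ when it is zero, and write $A^{1,2}(D)=\{f:f,f'\in A^2(D)\}$. A holomorphic function on $D$ is identified with its restriction to $I$.

Let
$$
w(z)=z^s(1-z)^s,\qquad Lu=w\,(u/w)'',\qquad 
\mathcal E=\{u\in\operatorname{Hol}(D):Lu\in A^2_\beta(D)\}.
$$
The space $\mathcal E$ is a Hilbert space with $\|u\|_{\mathcal E}^2=\|Lu\|^2_{A^2_\beta(D)}+|u(1/2)|^2+|u'(1/2)|^2$.

Let $\widetilde H^s(I)$ be the space of $H^s(\mathbb R)$ functions vanishing outside $I$, and let $X$ be its dual. The pairing $\langle\cdot,\cdot\rangle$ is bilinear. We denote by $\Lambda$ the positive self-adjoint realization of $(-\Delta)^s$ in $L^2(I)$ with form domain $\widetilde H^s(I)$, and we put $G=\Lambda^{-1}$. Both operators extend by duality.

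For a Hilbert space $U$ and $B\in\mathcal L(U,\mathcal D(\Lambda)')$, the input map
$$
\Phi_Tg=\int_0^Te^{-(T-t)\Lambda}Bg(t)\,dt \tag{2.2}
$$
is bounded from $L^2(0,T;U)$ to $X$, as an eigenfunction expansion shows.

The Martin kernels of $I$ are
$$
M_0(x)=x^{s-1}(1-x)^s/\Gamma(s),\qquad M_1=JM_0 .
$$
They belong to $L^2(I)$ and, extended by zero, are $s$-harmonic in $I$ [1]. As usual, the final states of (1.1) and (1.2) are defined by (2.2), with
$$
B_b(g_0,g_1)=\Lambda(g_0M_0+g_1M_1),\qquad 
(B_eg)(x)=c_s\int_W\frac{g(y)\,dy}{|x-y|^{1+\alpha}}
$$
respectively, where $c_s>0$ is the normalizing constant of $(-\Delta)^s$. The corresponding input maps are $\Phi_T^b$ and $\Phi_T^e$.

**Theorem 2.1.** *For every $s\in(1/2,1)$ and $T>0$, the operator $\Phi^b_T$ is bounded from $L^2(0,T;\mathbb C^2)$ onto $A^2(D)$. Moreover, $e^{-t\Lambda}$ restricts to a strongly continuous semigroup on $A^2(D)$.*

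**Theorem 2.2.** *For every $s\in(1/2,1)$, every $T>0$ and every nonempty open set $W$ with $\overline W\cap\overline I=\emptyset$, the operator $\Phi_T^e$ is bounded from $L^2((0,T)\times W)$ onto $\mathcal E$. Moreover, $e^{-t\Lambda}$ restricts to a strongly continuous semigroup on $\mathcal E$.*

**Corollary 2.3.** *Let $N$ be entire with $N(0)=N'(0)=0$. In the setting of Theorem 2.2, consider $\partial_tu+\Lambda u=N(u)+B_eg$ with $u(0)=u^0$. If $u^0\in\mathcal E$ and $g$ are small enough, this equation has a mild solution in $C([0,T];\mathcal E)$. For all sufficiently small $u^0,u^1\in\mathcal E$, some control gives $u(T)=u^1$.*

**Remark 2.4.** The rhombus is optimal at every boundary point $z_0$, since $w(z)(z-z_0)^{5/2}$ is reachable for both systems. In particular, the best lower bound for the radius of analyticity of reachable states at $x\in I$ is $\sin(\pi/(4s))\min(x,1-x)$.

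### 2.2. Roadmap of the proofs

Each theorem is proved in three steps.

1. We show that a half-line input map is an isomorphism onto a Bergman space on $\Sigma$ (Section 5).
2. We express the input map of the interval, modulo compact operators, through two half-line maps (Sections 6 and 7). By separation of singularities (Appendix II), its range has finite codimension.
3. We show that this codimension is zero (Section 4), using the compactness of $G$ on the target space (Appendix I).

Section 3 collects the necessary facts about $(-\Delta)^s$. The proofs use no previous controllability theorem.

## 3. Some background on the fractional Laplacian

### 3.1. The interval

Riesz's formula [6] gives the Green function of $(0,b)$ as
$$
\frac{|x-y|^{\alpha-1}}{4^s\Gamma(s)^2}\int_0^{\omega(b)}\frac{t^{s-1}\,dt}{\sqrt{1+t}},\qquad 
\omega(q)=\frac{4xy(q-x)(q-y)}{q^2(x-y)^2}.
$$
The substitution $t=\omega(q)$ turns it into
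$$
\frac{(xy)^s}{\Gamma(s)^2}\int_{\max(x,y)}^b(q-x)^{s-1}(q-y)^{s-1}q^{-\alpha}\,dq. \tag{3.1}
$$
Take $b=1$ and substitute $y=tq$ and $q=r+(1-r)x$. We obtain
$$
(Gf)(x)=\frac{w(x)}{\Gamma(s)^2}\int_0^1\!\!\int_0^1 f\big(tr+t(1-r)x\big)\,r^{s-1}t^s(1-t)^{s-1}\,dt\,dr. \tag{3.2}
$$

For $\operatorname{Re}\lambda>0$, set $\psi_\lambda=(1+\lambda G)^{-1}M_0$. The Laplace transform in $T$ of $\Phi_T^b(g_0,g_1)$ is then $\hat g_0(\lambda)\psi_\lambda+\hat g_1(\lambda)J\psi_\lambda$.

**Lemma 3.1.** (a) *For $\lambda>0$ and $f\in H^1(I)$,*
$$
\big((\lambda+\Lambda)^{-1}f\big)'=(\lambda+\Lambda)^{-1}f'+\langle f,\psi_\lambda\rangle\psi_\lambda-\langle f,J\psi_\lambda\rangle J\psi_\lambda .
$$
(b) *Every eigenfunction $\phi$ of $\Lambda$ satisfies $\langle M_1,\phi\rangle\neq0$.*

*Proof.* (a) By (3.1), the derivative of the Green function $\mathcal G$ of $I$ with respect to the right endpoint is $M_1(x)M_1(y)$. This is Hadamard's formula; see [10]. Reflection and translation invariance give
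$$
(\partial_x+\partial_y)\mathcal G=M_0(x)M_0(y)-M_1(x)M_1(y).
$$
The function $\mathcal G$ is continuous on $[0,1]^2$ and vanishes on its boundary. Integration by parts therefore yields
$$
(Gf)'=Gf'+\langle f,M_0\rangle M_0-\langle f,M_1\rangle M_1. \tag{3.3}
$$
Hence $G$ is compact on $H^1(I)$, and $1+\lambda G$ is invertible on that space. Apply (3.3) to $f-\lambda u=(1+\lambda G)^{-1}f$, where $u=(\lambda+\Lambda)^{-1}f$, and solve for $u'$.

(b) We may assume that $\phi$ is real, with eigenvalue $\lambda$. By (3.2), $(\phi/w)(1)=\lambda\langle M_1,\phi\rangle/\Gamma(1+s)$. The Pohozaev identity of Ros-Oton and Serra [25] states that $\Gamma(1+s)^2(\phi/w)(1)^2=\alpha\lambda\|\phi\|_{L^2}^2$. ∎

### 3.2. The half-line

The double sine function $S_2$ with periods $1$ and $\alpha$ is meromorphic on $\mathbb C$. It has no zeros or poles in $0<\operatorname{Re}\zeta<1+\alpha$, and it satisfies
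$$
S_2(\zeta)=2\sin(\pi\zeta/\alpha)S_2(\zeta+1),\qquad 
|S_2(b+i\xi)|\sim e^{\frac{\pi|\xi|}{\alpha}\left(\frac{1+\alpha}2-b\right)}\quad(|\xi|\to\infty), \tag{3.4}
$$
locally uniformly in $b\in\mathbb R$ [18, Section 1.2].

Consider the symmetric stable process with generator $-(-\Delta)^s$, started at $0$. Let $V(t,x)$ be the probability that it stays below $x$ up to time $t$. Let $F$ be the density of its supremum at an independent exponential time of mean one. Thus
$$
V(t,x)=V(1,xt^{-1/\alpha}),\qquad \int_0^\infty e^{-t}V(t,x)\,dt=\int_0^xF(y)\,dy. \tag{3.5}
$$
The next statement is the symmetric case of Proposition 1 and Theorems 5, 1(i) and 3(ii) of [18], in the arXiv numbering, combined with (3.4). See also [19].

**Theorem 3.2.** (a) *We have $F(x)=\int_0^\infty e^{-rx}\mu(r)\,dr$, where $\mu$ is positive and continuous, $\mu(r)=O(r^\alpha)$ as $r\to0$, and $\mu(r)\sim\pi^{-1}\sin(\pi s)r^{-s}$ as $r\to\infty$.*

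(b) *The Laplace transform $\varphi$ of $F$ satisfies $|\varphi(p)|\asymp(1+|p|)^{-s}$ for $\operatorname{Re}p\ge0$, and $\varphi(i\xi)\varphi(-i\xi)=(1+|\xi|^\alpha)^{-1}$ for real $\xi$.*

(c) *We have $V(t,x)=c\int_0^\infty e^{-tr^\alpha}E(rx)\,dr/r$, where $c>0$, $E(x)=O(\min(1,x^s))$, and*
$$
\int_0^\infty E(x)x^{\zeta-1}dx=\frac{\Gamma(\zeta)S_2(\zeta)}{2S_2(\zeta+s)}\qquad(-s<\operatorname{Re}\zeta<0).
$$

By (a), $F(x)\sim x^{s-1}/\Gamma(s)$ at $0$ and $F(x)=O(x^{-1-\alpha})$ at infinity. Also, $F$ is holomorphic for $\operatorname{Re}z>0$, with $|F(z)|\le F(\operatorname{Re}z)$.

Let $m(\zeta)=\int_0^\infty F(x)x^{\zeta-1}dx$ for $1-s<\operatorname{Re}\zeta<1+\alpha$. From (3.5),
$$
\int_0^\infty V(t,x)x^{\zeta-1}dx=-\frac{m(\zeta+1)}{\zeta\,\Gamma(1+\zeta/\alpha)}\,t^{\zeta/\alpha}\qquad(-s<\operatorname{Re}\zeta<0). \tag{3.6}
$$
By (c), the left side is also a positive multiple of $t^{\zeta/\alpha}\Gamma(-\zeta/\alpha)\Gamma(\zeta)S_2(\zeta)/S_2(\zeta+s)$. Euler's reflection formula, (3.4) and Stirling's formula give
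$$
m(\zeta)=c'\,\frac{\Gamma(\zeta)S_2(\zeta)}{S_2(\zeta+s-1)},\qquad 
|m(b+i\xi)|\asymp|\xi|^{b-1/2}e^{-2\Theta|\xi|}\quad(|\xi|\ge1), \tag{3.7}
$$
with $c'>0$, locally uniformly in $b$. In particular, $m$ extends to $0<\operatorname{Re}\zeta<1+\alpha$ without zeros. Its only singularity there is a simple pole at $1-s$.

## 4. A compactness–uniqueness criterion

The following proposition is a version, for reachable spaces, of the argument of Bardos, Lebeau and Rauch [3]. For related uses in parabolic control see [11, 23].

**Proposition 4.1.** *Let $\Phi_T$ be given by (2.2), and let $Y$ be a Hilbert space continuously embedded in $X$. Assume that:*

1. *for every $T>0$, $\operatorname{Ran}\Phi_T$ is a subspace of finite codimension of $Y$;*
2. *$G$ restricts to a compact operator on $Y$;*
3. *$GY+GBU$ contains a dense subspace of $Y$;*
4. *no eigenfunction of $\Lambda$ annihilates $BU$.*

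*Then $\Phi_T$ is bounded onto $Y$ for every $T>0$, and $e^{-t\Lambda}$ restricts to a strongly continuous semigroup on $Y$.*

*Proof.* By the closed graph theorem, $\Phi_T$ is bounded into $Y$. Its range $R_T$ has finite codimension, so it is closed.

The spaces $R_T$ increase with $T$, and $R_{a+h}=e^{-h\Lambda}R_a+R_h$. Fix $T>0$. The codimension is monotone and integer valued, so there are $0<a<a+h<T$ with $R_a=R_{a+h}$. By induction, $R_{a+nh}=R_a$ for all $n$. Thus $R_t=R_T$ for $t\geq T$, and $R:=R_T$ does not depend on $T$.

For $0\le t\le1$, the state $e^{-t\Lambda}\Phi_1g$ is the image under $\Phi_2$ of $g$ delayed by $1-t$ and extended by zero. Hence $e^{-t\Lambda}$ is a strongly continuous semigroup on $R$. For large $\lambda>0$, it follows that $(1+\lambda G)^{-1}=1-\lambda(\lambda+\Lambda)^{-1}$ maps $R$ into $R$. This operator is an automorphism of $Y$ by the Fredholm alternative, so it preserves codimension. It therefore maps $R$ onto $R$, which gives $GR\subset R$.

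Suppose that $R\ne Y$. Its annihilator is finite dimensional and invariant under the transpose of $G$. It thus contains some $\ell\neq0$ with $\ell\circ G=\nu\ell$, $\nu\in\mathbb C$.

If $\nu=0$, then $\ell$ vanishes on $R+GY$. For $g\in U$, integration by parts gives
$$
GBg=\Phi_1(t\mapsto tg)+G\Phi_1(t\mapsto g)\in R+GY.
$$
Assumption 3 gives $\ell=0$, a contradiction.

If $\nu\ne0$, the space $K=\ker(G|_Y-\nu)$ has the same finite dimension as the $\nu$-eigenspace of the transpose. Its nonzero elements are eigenfunctions of $\Lambda$, so $\nu>0$. The antilinear map $\phi\mapsto\langle\cdot,\overline\phi\rangle$ is injective from $K$ into that eigenspace, hence onto. Thus $\ell=\langle\cdot,\overline\phi\rangle$ for some eigenfunction $\phi$, and
$$
0=\ell(\Phi_1g)=\int_0^1e^{-(1-t)/\nu}\langle Bg(t),\overline\phi\rangle\,dt
$$
for every control $g$. This contradicts assumption 4. ∎

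## 5. From the half-line to Bergman spaces on a sector

For $\operatorname{Re}\lambda>0$ we write $\kappa=\lambda^{1/\alpha}$, so that $|\arg\kappa|<\Theta<\pi/2$. We put $F_\lambda(x)=\kappa^{1-s}F(\kappa x)$ for $x>0$, and $F_\lambda(x)=0$ for $x\le0$. The half-line analogue of $L$ is
$$
L_0u=z^s(z^{-s}u)''=u''-\frac{2s}{z}u'+\frac{s(s+1)}{z^2}u .
$$

For $\gamma\in\{0,\beta\}$, let $b_\gamma=1+\gamma/2$, and define
$$
n_0(\zeta)=\frac{m(\zeta)}{\Gamma\big(\frac12+\frac{\zeta-1}\alpha\big)},\qquad 
n_\beta(\zeta)=-\frac{(\zeta+s-2)(\zeta+s-1)\,m(\zeta-1)}{(\zeta-2)\,\Gamma\big(1+\frac{\zeta-2}\alpha\big)} .
$$
The factor $\zeta+s-2$ cancels the pole of $m$. By (3.7), $n_\gamma$ is holomorphic and zero-free for $|\operatorname{Re}\zeta-b_\gamma|<1-s$, and in this strip
$$
|n_\gamma(b_\gamma+\varepsilon+i\xi)|\asymp(1+|\xi|)^{\frac{1+\gamma}2+\varepsilon(1-\frac1\alpha)}e^{-\Theta|\xi|}\qquad(\xi\in\mathbb R). \tag{5.1}
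$$
For $t>0$ and $z\in\Sigma$, set
$$
q_\gamma(t,z)=\frac1{2\pi i}\int n_\gamma(\zeta)\,t^{\frac{\zeta-b_\gamma}\alpha-\frac12}z^{-\zeta}\,d\zeta,
$$
where the integral is over any vertical line of the strip. Using lines on both sides of $b_\gamma$, we see that $q_\gamma(\cdot,z)$ is bounded in $L^2(0,\infty)$, locally uniformly in $z$. We can therefore define holomorphic functions on $\Sigma$ by
$$
\Psi^\gamma g=\int_0^\infty q_\gamma(t,\cdot)g(t)\,dt,\qquad 
\Psi^\gamma_Tg=\int_0^Tq_\gamma(T-t,\cdot)g(t)\,dt .
$$
By Mellin inversion, the Laplace transform of $q_0(\cdot,x)$ is $F_\lambda(x)$.

Next let
$$
\Xi_Tg=\int_0^TV(T-t,\cdot)g(t)\,dt,\qquad 
(\mathcal Ig)(t)=\int_0^t\frac{g(t')\,dt'}{\sqrt{\pi(t-t')}} .
$$
Inversion of (3.6) shows that $V(t,\cdot)$ and $\Xi_Tg$ are holomorphic in $\Sigma$, and that $L_0V=q_\beta$. By (3.5), the Laplace transform of $\partial_xV$ is $\lambda^{-1/2}F_\lambda$. Consequently, for $g\in L^2(0,T)$,
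$$
(\Xi_Tg)'=\Psi_T^0\mathcal Ig,\qquad L_0\Xi_Tg=\Psi^\beta_Tg,\qquad \lim_{x\downarrow0}(\Xi_Tg)(x)=0. \tag{5.2}
$$
The last property follows from $0\le V\le1$ by dominated convergence.

The main result of this section replaces the theorem of Aikawa, Hayashi and Saitoh [2] for the Gaussian kernel.

**Proposition 5.1.** *For $\gamma\in\{0,\beta\}$, the operator $\Psi^\gamma$ is an isomorphism from $L^2(0,\infty)$ onto $A^2_\gamma(\Sigma)$. With $\sigma=(\alpha-1)(1-s)\in(0,1)$, we also have*
$$
\int_\Sigma|\Psi^\gamma g|^2\,\delta_\Sigma^{\gamma-\sigma}|z|^{s-1}\,dA\le C\int_0^\infty|g(t)|^2t^{s-1}\,dt. \tag{5.3}
$$

*Proof.* Let $b\in\mathbb R$ and $\nu>-1$. We apply the Paley–Wiener theorem for a strip in the variable $\log z$. The holomorphic functions for which the left side of (5.4) is finite are exactly the functions $f(z)=\frac1{2\pi}\int_{\mathbb R}\tilde f(\xi)z^{-b-i\xi}d\xi$ for which the right side is finite:
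$$
\int_\Sigma|f|^2|z|^{2b-2}(\Theta-|\arg z|)^\nu dA\asymp\int_{\mathbb R}|\tilde f(\xi)|^2\frac{e^{2\Theta|\xi|}}{(1+|\xi|)^{1+\nu}}\,d\xi. \tag{5.4}
$$
Indeed, Plancherel's theorem on the ray $\arg z=\theta$ produces the factor $e^{2\theta\xi}$, and
$$
\int_{-\Theta}^\Theta e^{2\theta\xi}(\Theta-|\theta|)^\nu d\theta\asymp e^{2\Theta|\xi|}(1+|\xi|)^{-1-\nu}.
$$

Take $\eta\in\{0,1-s\}$, $b=b_\gamma-s\eta$ and $\nu=\gamma-(\alpha-1)\eta$. For $g\in C_c(0,\infty)$ and $f=\Psi^\gamma g$,
$$
\tilde f(\xi)=n_\gamma(b+i\xi)\int_0^\infty g(t)\,t^{-\frac{1+\eta}2+\frac{i\xi}\alpha}\,dt .
$$
By (5.1), $|n_\gamma(b+i\xi)|^2$ is comparable to the reciprocal of the weight on the right side of (5.4). Plancherel's theorem gives
$$
\int_\Sigma|\Psi^\gamma g|^2\delta_\Sigma^\nu|z|^{-\eta}dA\asymp\int_0^\infty|g|^2t^{-\eta}dt .
$$
Both estimates extend by density. For $\eta=0$, division of $\tilde f$ by $n_\gamma$ proves surjectivity. ∎

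**Corollary 5.2.** *Let $T>0$.*

(a) *For $\gamma\in\{0,\beta\}$, the map $(g_0,g_1)\mapsto\Psi_T^\gamma g_0+J\Psi_T^\gamma g_1$ is bounded from $L^2(0,T;\mathbb C^2)$ to $A^2_\gamma(D)$, and its range has finite codimension.*

(b) *For $g\in L^\infty(0,T)$ and $y>0$,*
$$
\|(\Psi^0_Tg)(\cdot+y)\|_{A^{1,2}(D)}\le C_T\,(1+y^{\sigma/2-1})\|g\|_{L^\infty}.
$$

*Proof.* (a) By Proposition 5.1 and Proposition 9.1 below, $(g_0,g_1)\mapsto\Psi^\gamma g_0+J\Psi^\gamma g_1$ is bounded onto $A_\gamma^2(D)$. It suffices to show that $\Psi^\gamma$ is compact from $L^2(T,\infty)$ to $A^2_\gamma(D)$.

By (5.3), the image of the unit ball is bounded in $L^2(D,\delta_\Sigma^{\gamma-\sigma}dA)$. The region $\{\delta_\Sigma<\varepsilon\}$ therefore contributes $O(\varepsilon^\sigma)$ to the squared norm in $A^2_\gamma(D)$. The rest of $D$ is relatively compact in $\Sigma$, and Montel's theorem applies there.

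(b) Let $f=\Psi_T^0g$. We have $D+y\subset\Sigma$ and $\delta_\Sigma\ge y\sin\Theta$ on $D+y$. The bound for $f(\cdot+y)$ in $A^2(D)$ is immediate. Cauchy's estimate on discs of radius $\delta_\Sigma/2$, Fubini's theorem and (5.3) give, for each $R$,
$$
\int_\Sigma|f'|^2\delta_\Sigma^2\,dA+\int_{\Sigma\cap\{|z|<R\}}|f'|^2\delta_\Sigma^{2-\sigma}dA\le C_{T,R}\|g\|_{L^\infty}^2 .
$$
Use the first term for $y\ge1$ and the second for $y<1$. ∎

## 6. Proof of Theorem 2.1

We represent $\psi_\lambda$ by half-line solutions whose origins are spread over the exterior of $I$. The reduction of a convolution equation on an interval to a pair of Hankel equations is classical in Wiener–Hopf theory; see for instance [27]. What matters here is that all the translations are real and directed away from $I$.

**Proposition 6.1.** *There are $\lambda_0>0$ and functions $k_0(\lambda,y)$, $k_1(\lambda,y)$, holomorphic for $\operatorname{Re}\lambda>\lambda_0$ and continuous for $y\ge0$, such that*
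$$
|k_j(\lambda,y)|\le C|\lambda|^{-1}(1+y)^{-1-\alpha} \tag{6.1}
$$
*and, for $x\in I$,*
$$
\psi_\lambda(x)=F_\lambda(x)+\int_0^\infty\big[F_\lambda(x+y)k_0(\lambda,y)+F_\lambda(1-x+y)k_1(\lambda,y)\big]\,dy. \tag{6.2}
$$

*Proof.* For $x>0$, define
$$
h_\lambda(x)=\kappa\int_0^\infty e^{-r\kappa x}\frac{\mu(r)}{\varphi(r)}\,dr .
$$
Theorem 3.2 gives $\mu(r)/\varphi(r)\le Cr^\alpha$, so $|h_\lambda(x)|\le C|\lambda|^{-1}x^{-1-\alpha}$. Since $\varphi$ is the Laplace transform of $F$, for $\lambda>0$ we have
$$
\int_0^\infty F_\lambda(y)h_\lambda(x+y)\,dy=F_\lambda(x)\qquad(x>0). \tag{6.3}
$$

Consider the space of continuous functions on $[0,\infty)$ with finite norm $\sup_y(1+y)^{1+\alpha}|k(y)|$. On this space the operator
$$
(\mathcal H_\lambda k)(y)=\int_0^\infty h_\lambda(1+y+y')k(y')\,dy'
$$
has norm $O(|\lambda|^{-1})$. For $\lambda_0$ large, a Neumann series solves
$$
k_0=-\mathcal H_\lambda k_1,\qquad k_1=-h_\lambda(1+\cdot)-\mathcal H_\lambda k_0 . \tag{6.4}
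$$
The solution is holomorphic in $\lambda$ and satisfies (6.1).

Both sides of (6.2) are holomorphic with values in $L^1(I)$, so we may assume that $\lambda$ is real. Let $\psi(x)$ denote the right side, now for all $x\in\mathbb R$. For $x>1$, (6.3) and (6.4) give
$$
\int_0^\infty F_\lambda(1-x+y)k_1(y)\,dy=\int_0^\infty F_\lambda(y)k_1(x-1+y)\,dy=-F_\lambda(x)-\int_0^\infty F_\lambda(x+y)k_0(y)\,dy .
$$
Thus $\psi(x)=0$. The equation for $k_0$ gives $\psi(x)=0$ for $x<0$ in the same way.

By Theorem 3.2(b), the Fourier transform of $(1+(-\Delta)^s)F_1$ is $1/\varphi(-i\xi)$. This function is holomorphic with polynomial growth in the upper half-plane, so the distribution is supported in $(-\infty,0]$. Scaling, translation and reflection show that $(\lambda+(-\Delta)^s)\psi=0$ in $I$.

The integral in (6.2) is bounded in $x$. Hence $v=\psi+\lambda G\psi-M_0$ vanishes outside $\overline I$ and is $o(M_0+M_1)$ at the endpoints. It is real and $s$-harmonic in $I$, and therefore smooth there. For $\varepsilon>0$, the functions $\pm v-\varepsilon(M_0+M_1)$ are negative near the endpoints and cannot have a positive interior maximum. Thus $v=0$, that is, $\psi=\psi_\lambda$. ∎

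**Corollary 6.2.** *For every $T>0$,*
$$
\Phi_T^b(g_0,g_1)=\Psi^0_Tg_0+J\Psi_T^0g_1+\mathcal R_T(g_0,g_1),
$$
*where $\mathcal R_T$ is bounded from $L^2(0,T;\mathbb C^2)$ to $A^{1,2}(D)$.*

*Proof.* By symmetry we may take $g_1=0$. By (6.1) and the Paley–Wiener theorem, $k_j(\cdot,y)$ is the Laplace transform of a function $K_{j,y}$ with $\|e^{-\lambda_0t}K_{j,y}\|_{L^2(0,\infty)}\le C(1+y)^{-1-\alpha}$. Hence
$$
\|K_{j,y}*g_0\|_{L^\infty(0,T)}\le C_T(1+y)^{-1-\alpha}\|g_0\|_{L^2}.
$$
Formula (6.2) and uniqueness of Laplace transforms give, as distributions on $I$,
$$
\mathcal R_T(g_0,0)(x)=\int_0^\infty\big[\Psi_T^0(K_{0,y}*g_0)(x+y)+\Psi_T^0(K_{1,y}*g_0)(1-x+y)\big]dy .
$$
By Corollary 5.2(b), this integral converges in $A^{1,2}(D)$ with the required bound. ∎

*Proof of Theorem 2.1.* We apply Proposition 4.1 with $Y=A^2(D)$. The embedding $A^{1,2}(D)\subset A^2(D)$ is compact, and compact perturbations preserve finite codimension of the range. Corollaries 5.2(a) and 6.2 therefore give assumption 1. The embedding in $X$ and assumptions 2 and 3 follow from Proposition 8.2 below. Assumption 4 follows from Lemma 3.1(b). ∎

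## 7. Proof of Theorem 2.2

Let $\mathcal S_Tf=\int_0^Te^{-(T-t)\Lambda}f(t)\,dt$, so that $\Phi_T^e=\mathcal S_TB_e$. Differentiation in space relates this operator to the boundary system.

**Lemma 7.1.** *There are bounded operators $P_0,P_1:L^2(0,T;H^2(I))\to L^2(0,T)$ such that $f\mapsto P_jf-f(\cdot,j)$ is compact and*
$$
(\mathcal S_Tf)'=\mathcal S_T(\partial_xf)+\Phi_T^b(\mathcal IP_0f,-\mathcal IP_1f). \tag{7.1}
$$

*Proof.* The function $\lambda^{1/2}F_\lambda(x)=\kappa F(\kappa x)$ has integral one on $(0,\infty)$. Since $\operatorname{Re}\kappa\ge|\kappa|\cos\Theta$, it is bounded in $L^1$, and its first absolute moment is $O(|\kappa|^{-1})$. Together with Proposition 6.1, this gives
$$
\big|\lambda^{1/2}\langle f,\psi_\lambda\rangle-f(0)\big|\le C|\lambda|^{-1/\alpha}\|f\|_{C^1[0,1]}\qquad(\operatorname{Re}\lambda>\lambda_0).
$$
As $1/\alpha>1/2$, the functional on the left is the Laplace transform of some $\theta\in L^2_{\rm loc}([0,\infty);H^2(I)')$. Convolution with $\theta$ is a Hilbert–Schmidt operator on $(0,T)$. Put $P_0f=f(\cdot,0)+\theta*f$ and $P_1=P_0J$. The Laplace transform of (7.1) is then Lemma 3.1(a). ∎

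**Proposition 7.2.** *The operator $\Phi_T^e$ is bounded into $\mathcal E$, and*
$$
L\Phi^e_T-\Psi_T^\beta P_0B_e-J\Psi^\beta_TP_1B_e
$$
*is compact from $L^2((0,T)\times W)$ to $A^2_\beta(D)$.*

*Proof.* Let $f=B_eg$, $u=\mathcal S_Tf$ and $u_j=\Xi_TP_jf$ for $j=0,1$. All the bounds below are linear in $\|g\|$.

Since $W$ is at positive distance from $I$, the function $f(t,\cdot)$ is holomorphic in a fixed vertical strip containing $\overline D$. Each $\partial_x^kf$ belongs to both $L^2(0,T;A^2(D))$ and $L^2(0,T;H^2(I))$. By Theorem 2.1, $\mathcal S_T(\partial^k_xf)\in A^2(D)$. Applying (7.1) to $\partial_xf$, we find that $\mathcal S_T(\partial_xf)\in A^{1,2}(D)$.

Now (7.1), Corollary 6.2 and (5.2) give
$$
u=u_0+Ju_1+u_2,\qquad u_0,u_1\in A^{1,2}(D),\qquad u_2\in H^2(D)\cap\operatorname{Hol}(D).
$$
Set $e=Lu-L_0u_0-JL_0u_1$. We claim that $e\in A^2_{\beta/2}(D)$.

Away from $0$ and $1$, the function $e$ is the sum of $u_2''$ and of terms of order at most one in $u$, $u_0$ and $Ju_1$, with bounded coefficients. It is thus square integrable there.

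By symmetry, it remains to consider $D_0=D\cap\{|z|<1/4\}$. The function $Ju_1$ is holomorphic near $\overline{D_0}$, so $\tilde u=u-u_0$ belongs to $H^2(D_0)$. We have $u\in\widetilde H^s(I)$ because $f\in L^2(0,T;L^2(I))$. Hence $u(0)=0$, and $\tilde u(0)=0$ by (5.2). The Sobolev embeddings show that $u$, $\tilde u'$ and $\tilde u/z$ belong to $L^p(D_0)$ for every $p<\infty$. Moreover,
$$
e=\frac{2s}{1-z}\Big(u'-\frac{su}{z}\Big)+\frac{s(s+1)}{(1-z)^2}\,u+L_0\tilde u-JL_0u_1 .
$$
Thus $|e|\le e_1+e_2/|z|$ on $D_0$, where $e_1\in L^2$ and $e_2\in L^p$ for every $p<\infty$. Since $\delta\le|z|$, Hölder's inequality proves the claim.

The embedding $A^2_{\beta/2}(D)\subset A^2_\beta(D)$ is compact by Montel's theorem. Finally, $L_0u_j=\Psi_T^\beta P_jf$ by (5.2). ∎

*Proof of Theorem 2.2.* We apply Proposition 4.1 with $Y=\mathcal E$. The embedding in $X$ and assumption 2 are in Proposition 8.2.

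The functions $|y|^{-1-\alpha}$ and $|1-y|^{-1-\alpha}$ are linearly independent on $W$. Hence the map
$$
L^2(W)\ni g\longmapsto\big((B_eg)(0),(B_eg)(1)\big)\in\mathbb C^2 \tag{7.2}
$$
is onto. By Lemma 7.1, the range of $(P_0B_e,P_1B_e)$ has finite codimension in $L^2(0,T;\mathbb C^2)$. By Corollary 5.2(a) and Proposition 7.2, the range of $L\Phi_T^e$ has finite codimension in $A^2_\beta(D)$. Since $\ker L$ has dimension two, assumption 1 holds.

Let $p$ be a polynomial. By (7.2), there is $g\in L^2(W)$ such that $p-B_eg$ vanishes at $0$ and $1$. This function is holomorphic near $\overline D$, so $L(p-B_eg)=O(|z(1-z)|^{-1})$. As $\beta>0$, we get $p-B_eg\in\mathcal E$. Therefore $Gp\in G\mathcal E+GB_eL^2(W)$, and assumption 3 follows from Proposition 8.2.

Finally, suppose that $\phi\in L^2(I)$ annihilates the range of $B_e$. Then $\int_I\phi(x)|x-y|^{-1-\alpha}dx$ vanishes on $W$. By analyticity it vanishes on a component of $\mathbb R\setminus\overline I$. Its expansion at infinity shows that all moments of $\phi$ are zero. Thus $\phi=0$, and assumption 4 holds. ∎

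*Proof of Corollary 2.3.* We follow the usual linearization argument, as in [11]. For $t\le T$, the state $\Phi^e_tg$ is the image under $\Phi^e_T$ of $g$ delayed by $T-t$. It therefore depends continuously on $t$ in $\mathcal E$. By Lemma 8.1, $u\mapsto N(u)$ is smooth on $\mathcal E$, with zero derivative at the origin. The implicit function theorem solves
$$
u(t)=e^{-t\Lambda}u^0+\Phi_t^eg+\mathcal S_t(N(u))
$$
in $C([0,T];\mathcal E)$ for small $(u^0,g)$. At the origin, the derivative of $(u^0,g)\mapsto(u^0,u(T))$ is onto $\mathcal E^2$ by Theorem 2.2. The local surjectivity theorem concludes the proof. ∎

## 8. Appendix I: The Green operator on spaces of holomorphic functions

Put $\rho(z)=|z(1-z)|$. On $D$ we have $\rho(x+iy)\asymp x(1-x)$ and $\delta\le C\rho$.

**Lemma 8.1.** *For every $\varepsilon>0$ and $u\in\mathcal E$,*
$$
|u|\le C\|u\|_{\mathcal E},\qquad |u''|\le C_\varepsilon\,\delta^{s-2-\varepsilon}\|u\|_{\mathcal E}\qquad\text{on }D.
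$$
*Moreover, $\|u_1u_2\|_{\mathcal E}\le C\|u_1\|_{\mathcal E}\|u_2\|_{\mathcal E}$.*

*Proof.* Let $u=wv$ have norm one. The mean value inequality gives $|Lu|\le C\delta^{-1-\beta/2}$, that is, $|v''|\le C\delta^{s-2}\rho^{-s}$. Integrate from $1/2$ along $I$, and then vertically, using (2.1). This yields
$$
|v'|\le C\delta^{s-1}\rho^{-s},\qquad |v|\le C(1+|\log\rho|).
$$
The pointwise bounds follow from Leibniz's rule. For $u_1,u_2$ of norm one, the same rule gives
$$
|L(u_1u_2)|\le C\big(|Lu_1|+|Lu_2|+\delta^{-\beta}(1+|\log\rho|)^2\big).
$$
The right side belongs to $L^2(\delta^\beta dA)$ because $\beta<1$. ∎

**Proposition 8.2.** *Let $Y=A^2(D)$ or $Y=\mathcal E$. Then $Y$ is continuously embedded in $X$, and $G$ restricts to a compact operator on $Y$. If $\mathcal P$ is the space of polynomials, then $G\mathcal P=w\mathcal P$ is dense in $Y$.*

*Proof.* For $f\in A^2(D)$ we have $|f|\le C\|f\|/\delta$. For $\chi\in\widetilde H^s(I)$, the Hölder embedding gives $|\chi|\le C\|\chi\|\delta^{s-1/2}$ on $I$. Hence $\mathcal E\subset A^2(D)\subset X$ continuously.

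For $t,r\in(0,1)$, put
$$
\tau=t(1-r),\qquad \eta=tr(1-t)\sin\Theta,\qquad a_{t,r}(z)=tr+\tau z .
$$
By (2.1),
$$
\delta(a_{t,r}(z))\ge\tau\delta(z)+\eta\qquad(z\in D). \tag{8.1}
$$
Thus $a_{t,r}(D)$ is relatively compact in $D$. The operators $C_{t,r}f=w\cdot(f\circ a_{t,r})$ are consequently compact on $Y$ and depend continuously on $(t,r)$ in norm.

For $f\in A^2(D)$, (8.1) gives $|f(a_{t,r}(x))|\le C(\tau\eta\,\delta(x))^{-1/2}$. The function $(\tau\eta)^{-1/2}$ is integrable for the measure in (3.2), because $s>1/2$. Truncating $f$ near the endpoints and passing to the limit shows that (3.2) holds for $f$. To prove compactness, it now suffices to show that $\|C_{t,r}\|$ is integrable for this measure.

On $A^2(D)$, a change of variables gives $\|C_{t,r}\|\le C/\tau$, while (8.1) gives $\|C_{t,r}\|\le C/\eta$. Hence $\|C_{t,r}\|\le C(\tau\eta)^{-1/2}$, as required.

On $\mathcal E$, choose $\varepsilon>0$ with $\beta+4\varepsilon<1$, and write $2-s+\varepsilon=(\beta+2\varepsilon)+(s-\varepsilon)$. Lemma 8.1 and (8.1) give
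$$
|(u\circ a_{t,r})''|\le C\tau^2(\tau\delta)^{-\beta-2\varepsilon}\eta^{\varepsilon-s}\|u\|_{\mathcal E}
\le C\delta^{-\beta-2\varepsilon}\eta^{\varepsilon-s}\|u\|_{\mathcal E}.
$$
The function $\delta^{-\beta-2\varepsilon}$ belongs to $L^2(\delta^\beta dA)$. The value and the derivative at $1/2$ are controlled by $\sup_D|u|$. Therefore $\|C_{t,r}\|\le C\eta^{\varepsilon-s}$, which is integrable too.

By (3.2), $Gz^n/w$ is a polynomial of degree exactly $n$. Hence $G\mathcal P=w\mathcal P$.

Polynomials are dense in the Bergman spaces of $D$ with weights $1$ and $\rho^\alpha\delta^\beta$. Indeed, up to a constant factor, these weights increase along segments directed towards $1/2$. The dilates $f(\frac12+c(z-\frac12))$ therefore stay bounded and converge weakly to $f$ as $c\uparrow1$. Each dilate is a uniform limit of polynomials by Runge's theorem.

Applying this to $(u/w)''$ proves that $w\mathcal P$ is dense in $\mathcal E$. For a polynomial $p$, the function $p/w$ belongs to $A^2(D)$ since $s<1$. Approximating it by polynomials proves that $w\mathcal P$ is dense in $A^2(D)$. ∎

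## 9. Appendix II: Separation of singularities with a distance weight

For $\gamma=0$, the following result is due to Hartmann and Orsoni [16]. We give a proof which covers our weights. It represents Bergman functions as Beurling transforms of exterior densities, in the manner of [22].

**Proposition 9.1.** *For $0\le\gamma<1$, we have $A^2_\gamma(D)=A^2_\gamma(\Sigma)+JA^2_\gamma(\Sigma)$.*

*Proof.* The sum is contained in $A^2_\gamma(D)$ because $\delta\le\delta_\Sigma$.

Conversely, let $f\in A^2_\gamma(D)$ and let $Q$ be a primitive of $f$. Since $\gamma<1$, Hölder's inequality gives $Q\in W^{1,p}(D)$ for some $p>1$. Map $D$ to a disc by a bi-Lipschitz homeomorphism of the plane, reflect across the circle, and cut off. This extends $Q$ to a compactly supported $\widetilde Q\in W^{1,p}(\mathbb C)$ with
$$
\int_{\mathbb C}|\nabla\widetilde Q|^2\operatorname{dist}(z,\partial D)^\gamma\,dA<\infty .
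$$
The function $h=\bar\partial\widetilde Q$ vanishes in $D$. If $\mathcal B$ is the Beurling transform, then $\mathcal Bh=\partial\widetilde Q$, which equals $f$ in $D$.

Let $h_0=h\mathbf 1_{\{\operatorname{Re}z<1/2\}}$. This function vanishes in $\Sigma$. Outside $\Sigma$ we have $\operatorname{dist}(z,\partial\Sigma)\le\operatorname{dist}(z,\partial D)$, so $h_0$ is square integrable for the weight $\operatorname{dist}(z,\partial\Sigma)^\gamma$. This is a Muckenhoupt $A_2$ weight, being comparable to a bi-Lipschitz image of $|\operatorname{Im}z|^\gamma$. The Beurling transform is bounded on $L^2$ for every such weight [8]. Hence $\mathcal Bh_0$, which is holomorphic in $\Sigma$, belongs to $A^2_\gamma(\Sigma)$. By symmetry, $\mathcal B(h-h_0)\in JA^2_\gamma(\Sigma)$. ∎
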